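\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22cm,width=16.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
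\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Weights and mapping-space classes]{Weights and mapping-space Gromov--Witten classes of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A moduli space of holomorphic curves defines a homology class in the space of all continuous maps. This class refines the Gromov--Witten invariants. McDuff and Smith--Ward used it, for special targets, to separate symplectic forms with equal Gromov--Witten invariants.

We determine the class rationally, in every genus and degree, for all simply connected projective manifolds with torsion-free second homology. Every mapping-space invariant is a polynomial in ordinary Gromov--Witten invariants, given by the mixed Hodge theory of the homotopy type. For rational curves of minimal degree, we show that projective manifolds with the same cohomology ring and descendant invariants have the same mapping-space class, up to a rational homotopy equivalence. The main tool is a weight theorem for the space of continuous maps from a family of nodal curves.
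\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Mapping-space Gromov--Witten classes}
Let $X$ be a smooth complex projective variety, let $\beta\ne0$ be a curve class, and let $M=\Mbar_{g,n}(X,\beta)$. Homology and cohomology have rational coefficients unless stated otherwise. By the \emph{ordinary Gromov--Witten invariants} of $X$ we mean the numbers
\begin{equation}\label{eq:GW}
\int_{[\Mbar_{h,m}(X,\beta')]^{\vir}}\gamma\cdot\prod_{j=1}^m\ev_j^*\alpha_j,
\qquad \gamma\in H^*(\Mbar_{h,m}),\quad \alpha_j\in H^*(X).
\end{equation}

The virtual class can be paired with more classes than these. Fix an open substack $\fU$ of the stack of prestable $n$-pointed curves of genus $g$ which contains the domains of all maps in $M$. A \emph{continuous family} over a space $T$ consists of a continuous map $T\to\fU$ and a continuous map from the induced curve $C_T$ to $X$, of class $\beta$ on each fiber. Let $\fB=\fB_{g,n}(X,\beta)$ be the realization of the simplicial groupoid of continuous families over the standard simplices. A class $\kappa\in H^k(\fB)$ gives a class $\kappa(T)\in H^k(T)$ for each continuous family, compatibly with pull-back. The image of $[M]^{\vir}$ in $H_*(\fB)$ is the \emph{mapping-space Gromov--Witten class}.

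The basic case is $g=n=0$ with $\beta$ \emph{minimal}, meaning that every map in $M$ has smooth domain. We then take $\fU$ to be the stack of smooth curves, so that $\fB$ is the homotopy quotient of $\Map_\beta(S^2,X)$ by $SO(3)$.

The cohomology of $\fB$ contains secondary classes, such as Hopf invariants, which do not come from the cohomology of $X$. McDuff \cite{McD87} used one of them to find cohomologous, deformation equivalent, non-isotopic symplectic forms on $S^2\times S^2\times T^2$. Smith and Ward \cite{SW26} recast her invariant as a mapping-space class and obtained simply connected examples on $\PP^j\times Y$, with $Y$ a Fano hypersurface. They point out that they have no access to the mapping space of a general target, and their computation uses the projection to $\PP^j$. These works leave open how to compute the class in general, and how much information it holds beyond \eqref{eq:GW}.

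We answer both questions for projective targets. Throughout the paper, \emph{$X$ is simply connected and $H_2(X,\Z)$ is torsion-free}. In \S\ref{sec:ordinary} we define the \emph{ordinary classes} in $H^*(M)$. They are built from evaluation classes, cotangent classes and classes on moduli of stable curves by gluing and forgetful maps.

\begin{thm}\label{thm:main}
For all $g,n,\beta$ and every $\kappa\in H^k(\fB)$, there is an ordinary class $\tau\in H^k(M)$ such that
\[
\kappa(B)=b^*\tau
\]
for every morphism $b:B\to M$ from a smooth projective variety. In particular
\[
\int_{[M]^{\vir}}\kappa=\int_{[M]^{\vir}}\tau ,
\]
and this number is a polynomial in the ordinary Gromov--Witten invariants of $X$.
\end{thm}

The class $\tau$ represents the weight $k$ component of $\kappa$. It is constructed from the cochain algebra of $X$, with its mixed Hodge structure, and from a choice of polarizations. No count of curves enters its construction. In the setting of \cite{McD87,SW26} the dependence on the Hodge structure can be absorbed in a homotopy equivalence.

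\begin{thm}\label{thm:minimal}
Let $\beta$ and $\beta'$ be minimal curve classes on two such varieties $X$ and $X'$. Let $\varphi:H^*(X')\to H^*(X)$ be an isomorphism of graded rings whose dual sends $\beta$ to $\beta'$. Suppose that $\varphi$ identifies the genus-zero descendant invariants in these two classes. Then $\varphi$ is induced by a homotopy equivalence $X_\Q\to X'_\Q$ of rationalizations which identifies the two mapping-space Gromov--Witten classes.
\end{thm}

\begin{remark}
Theorem~\ref{thm:minimal} is consistent with \cite{SW26}. When $X$ and $X'$ are two complex structures on one manifold and $\varphi$ is the identity, the equivalence need not be the identity. The examples of Smith and Ward are of this kind. We make no claim about integral homology, or about targets with nontrivial fundamental group, such as McDuff's original example.
\end{remark}

\subsection{The strategy}
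The space $\fB$ is not algebraic, and the maps it classifies are only continuous. We nevertheless give its cohomology weights, after pulling back to a smooth parameter space $S$ of polarized nodal curves. Call the resulting space $Z$. There are then three steps.

First, $H^k(Z)$ has weights at least $k$, and pull-back to an algebraic family preserves weights. The virtual class is a combination of fundamental classes of smooth projective varieties. It therefore sees only the weight $k$ part of $H^k(Z)$.

Second, the weight $k$ part is spanned by integrals over fiber powers of the universal curve. These are classes with additional markings that are allowed to collide.

Third, we separate the additional markings and describe the pure cohomology of the resulting parameter spaces. The axioms of Gromov--Witten theory then reduce every integral to \eqref{eq:GW}.

\subsection{Weight theorem}
The first two steps form the following statement. See Theorem~\ref{thm:weight} for the precise version.

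\begin{theorem}
Let $C\to S$ be a family of nodal curves over a smooth variety, and let $Z$ be the space of continuous maps from its fibers to $X$ with prescribed algebraic degrees on the components. Then $H^k(Z)$ has a mixed Hodge structure of weights at least $k$, compatible with all algebraic families of maps. Its weight $k$ part is spanned by fiber integrals of classes on $X^l$ against pure classes on the fiber powers $C^l$, for $l\ge0$.
\end{theorem}

For a fixed domain, the model of the mapping space that we use is due to Haefliger \cite{Hae82} and Brown--Szczarba \cite{BS97}. Its sheaf-theoretic form follows the treatment of the Atiyah--Bott formula by Gaitsgory and Lurie \cite{GL19}. Weights on homotopy types go back to Deligne--Griffiths--Morgan--Sullivan \cite{DGMS75}, Morgan \cite{Mor78} and Hain \cite{Hai87}. We use the functorial formulation of Cirici and Horel \cite{CH20}. Oprea \cite{Opr06} used weights and stratifications to generate the cohomology of spaces of genus-zero stable maps to flag varieties, and Appendix~\ref{app} follows that pattern. The work needed here is to let the domain degenerate, to fix the degree on each component, and to compare with algebraic families.

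\subsection{Plan of the paper}
Section~\ref{sec:weight} proves the weight theorem. Section~\ref{sec:GW} deduces Theorems~\ref{thm:main} and~\ref{thm:minimal}. Appendix~\ref{app} computes the pure cohomology of the parameter spaces.

\section{Weight theorem for spaces of continuous maps}\label{sec:weight}

\subsection{The setup}\label{sec:setup}

\begin{definition}
A \emph{base datum} consists of a smooth quasi-projective variety $S$, a projective family $\pi:C\to S$ of curves in $\fU$, and a class
\[
\xi=\sum_i\xi_i\otimes\ell_i\in H^2(C)\otimes H_2(X).
\]
Here the $\xi_i$ are rational combinations of Chern classes of algebraic line bundles, and the $\ell_i$ are rational combinations of curve classes. We require $\xi(D)\in H_2(X,\Z)$ for every component $D$ of every fiber, and $\xi(C_s)=\beta$.

An \emph{algebraic family} over the datum consists of a quasi-projective variety $T$ and morphisms $\rho:T\to S$ and $f:C_T\to X$, such that $f_*[D]=\xi(D)$ for every component $D$ of every fiber.
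\end{definition}

Choose a finite semialgebraic triangulation of a compactification of $S$, such that $S$ is a union of open simplices and each $R^j\pi_*\Z$ is constant on each of them. Let $P$ be the poset of simplices in $S$, ordered by the face relation. Its nerve $|P|$ embeds in $S$ by barycentric subdivision, as a deformation retract. Let $\St\sigma$ be the open star of $\sigma\in P$, and put $C_\sigma=\pi^{-1}(\St\sigma)$. By constructibility and proper base change,
\begin{equation}\label{eq:star}
H^*(C_\sigma,\Z)\xrightarrow{\ \sim\ }H^*(C_s,\Z)\qquad\text{for }s\in\sigma .
\end{equation}

Let $F(\sigma)$ be the realization of the singular set of the space of maps $C_\sigma\to X$ which induce $\xi$ on $H_2$. Restriction makes $F$ a covariant functor on $P$. Define
\[
Z=\hocolim_{\sigma\in P}F(\sigma).
\]
A point of $Z$ is represented by a chain $\sigma_0<\dots<\sigma_p$, a point $s$ of the corresponding simplex of $|P|$, and a map $h:C_{\sigma_0}\to X$. Since $s\in\St\sigma_0$, we can restrict $h$ to $C_s$. This defines a continuous family over $Z$.

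\begin{lemma}\label{lem:cl}
An algebraic family determines a homotopy class $\cl:T\to Z$ such that $\kappa(T)=\cl^*\kappa(Z)$ for all $\kappa\in H^*(\fB)$.
\end{lemma}

\begin{proof}
Triangulate $T$ so that $\rho$ sends each open simplex into an open simplex. This gives a map of posets $\phi:P'\to P$. Define $C'_\upsilon$ and $F'(\upsilon)$, for $\upsilon\in P'$, using $C_T\to T$. By \eqref{eq:star}, the map $C'_\upsilon\to C_{\phi(\upsilon)}$ is an integral homology equivalence. As $X$ is simply connected, $F(\phi(\upsilon))\to F'(\upsilon)$ is a weak equivalence. The restrictions of $f$ give compatible points of the spaces $F'(\upsilon)$. We define $\cl$ by
\[
T\simeq|P'|\longrightarrow\hocolim_{P'}F'\xleftarrow{\ \simeq\ }\hocolim_{P'}F\circ\phi\longrightarrow Z .
\]

The family on the second space restricts to the given family on $|P'|$. It remains to compare the two families on the third space. Over a point $t\in|P'|$, they restrict the same map $h$ to the fibers over $\rho(t)$ and over $|\phi|(t)$. These two points lie in the same open simplex of $S$. Moving along the segment between them gives a continuous family over the product with an interval. Hence the two families have the same class $\kappa$.
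\end{proof}

Write $\pi^l:C^l\to S$ for the $l$-fold fiber power. A class $\gamma\in\Ext^j(R\pi^l_*\Q,\Q_S)$ induces, by proper base change, a map $\rho^*\gamma:H^a(C^l_T)\to H^{a+j}(T)$. If $d=\dim S$, then
\begin{equation}\label{eq:BM}
\Ext^j(R\pi^l_*\Q,\Q_S)=H^{\rm BM}_{2d-j}(C^l)(-d),
\end{equation}
which is a mixed Hodge structure of weights at least $j$.

\begin{theorem}\label{thm:weight}
The groups $H^k(Z)$ carry mixed Hodge structures with the following properties.
\begin{enumerate}
\item The weights of $H^k(Z)$ are at least $k$.
\item For every algebraic family, $\cl^*:H^k(Z)\to H^k(T)$ is a morphism of mixed Hodge structures.
\item There are morphisms of mixed Hodge structures
\[
\iota_l:\Ext^j(R\pi^l_*\Q,\Q_S)\otimes H^a(X^l)\longrightarrow H^{j+a}(Z)
\]
such that $\cl^*\iota_l(\gamma\otimes\alpha)=(\rho^*\gamma)\big((f^l)^*\alpha\big)$ for every algebraic family.
\item The space $W_kH^k(Z)$ is spanned by the classes $\iota_l(\gamma\otimes\alpha)$ with $j+a=k$ and $\gamma\in W_j$.
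\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{The Hodge-theoretic model}\label{sec:model}
We use the following facts about Saito's mixed Hodge modules \cite{Sai90}. By \cite{Tub}, the categories $D^b\mathrm{MHM}(T)$ are symmetric monoidal stable $\infty$-categories with the six operations. The realization functor to constructible complexes commutes with these operations. It is exact for the constructible $t$-structure and faithful on its heart. A complex has weights at most $w$ exactly when the $j$-th cohomology of each stalk has weights at most $j+w$, for all $j$. If $E$ has weights at most $-w$ on a smooth variety $S$, then $\Ext^j(E,\Q_S)$ has weights at least $j+w$.

Let $D^b_c(T)$ denote semialgebraically constructible complexes, and set
\[
\cD_H(T)=\Ind\big(D^b\mathrm{MHM}(T)^{\op}\big),\qquad
\cD(T)=\Ind\big(D^b_c(T)^{\op}\big).
\]
Write $E^\vee$ for the object defined by a complex $E$, and $\one=\Q_T^\vee$ for the unit. Over a point we identify $E^\vee$ with the linear dual of $E$. Tensor products, pull-backs and realization extend to these categories and preserve colimits. We denote the pull-back of an object $V$ from the point by $V_T$. The functor $V\mapsto V_T$ has a colimit-preserving right adjoint $\Gamma(T,-)$, with
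\[
\Gamma(T,E^\vee)=R\mathrm{Hom}(E,\Q_T).
\]

Since $\pi$ is proper, $\pi^*$ has the left adjoint $\pi_\sharp(E^\vee)=(R\pi_*E)^\vee$, which satisfies base change and the projection formula. On commutative algebras, $\pi^*$ therefore has a left adjoint $\pi_\otimes$, and
\[
\pi_\otimes\Sym(V)=\Sym(\pi_\sharp V).
\]
Every algebra is the realization of a simplicial object of free algebras. Hence $\pi_\otimes$ commutes with base change and with the realization functor $\cD_H\to\cD$.

Let $A=\Gamma(X,\one)$ be the cochain algebra of $X$, a commutative algebra in $\cD_H(\pt)$. Put
\[
K=R\pi_*\Q,\qquad \cA=\pi_\otimes(A_C),\qquad \cH=\big(R^2\pi_*\Q\otimes H_2(X)\big)^\vee .
\]
There is a canonical map $K^\vee\otimes A_S\to\cA$.

We next fix the degrees. The reduced cochains of $X$ at a base point have cohomology in degrees at least two, so truncation gives $H^2(X)[-2]\to A$. Together with the truncation $K\to R^2\pi_*\Q[-2]$, this gives a map $\cH\to\cA$. The class $\xi$ defines a morphism of Hodge modules $\Q_S\to R^2\pi_*\Q\otimes H_2(X)$, hence a map $\cH\to\one$. Define
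\[
\cA_\xi=\cA\otimes_{\Sym(\cH)}\one,
\qquad\text{and let}\qquad
\iota:\Sym(K^\vee\otimes A_S)\longrightarrow\cA_\xi
\]
be the canonical algebra map.

\begin{lemma}\label{lem:weights}
The group $H^k\Gamma(S,\cA_\xi)$ has weights at least $k$, and $\iota$ induces a surjection on the weight $k$ parts of $H^k\Gamma(S,-)$.
\end{lemma}

\begin{proof}
Let $\cW_w\subset\cD_H(S)$ be generated under colimits and extensions by the objects $E^\vee$ with $E$ of weights at most $-w$. Then
\[
\cW_w[1]\subset\cW_{w+1},\qquad \cW_w\otimes\cW_{w'}\subset\cW_{w+w'} .
\]
For $V\in\cW_w$, the group $H^k\Gamma(S,V)$ has weights at least $k+w$, because $S$ is smooth. If a simplicial object $V_\bullet$ has all terms in $\cW_0$, its skeletal filtration shows that the cofiber of $V_0\to|V_\bullet|$ lies in $\cW_1$.

The objects $K^\vee$, $\cH$ and $A_S$ lie in $\cW_0$, by the criterion on stalks. For $A_S$ this uses that $X$ is smooth and projective. The standard free resolution of $A$ has terms $\Sym^{\circ(p+1)}(A)$, where the exponent denotes iteration of the functor. Applying $\pi_\otimes$ gives
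\begin{equation}\label{eq:bar}
\cA=\big|\,[p]\mapsto\Sym\big(K^\vee\otimes\Sym^{\circ p}(A)_S\big)\big| .
\end{equation}
Thus $\cA\in\cW_0$, and $\Sym(K^\vee\otimes A_S)\to\cA$ has cofiber in $\cW_1$. The bar construction
\[
\cA_\xi=\big|\,[p]\mapsto\cA\otimes\Sym(\cH)^{\otimes p}\big|
\]
shows in the same way that $\cA\to\cA_\xi$ has cofiber in $\cW_1$. So $\cA_\xi\in\cW_0$, and the cofiber of $\iota$ lies in $\cW_1$. The lemma follows from the long exact sequence and strictness.
\end{proof}

\subsection{Comparison with the mapping space}
For a space $Y$ and a commutative algebra $R$, let $Y\otimes R$ be the colimit in commutative algebras of the constant diagram $R$ over $Y$. Evaluation gives an algebra map $Y\otimes C^*(X)\to C^*(\Map(Y,X))$. The next lemma is a form of the theorem of Haefliger and Brown--Szczarba.

\begin{lemma}\label{lem:Haefliger}
Let $Y$ be a connected finite complex with $H^2(Y,\Z)$ torsion-free and $H^j(Y,\Z)=0$ for $j>2$. Let $\xi\in H^2(Y,H_2(X,\Z))$, and let $\Map_\xi(Y,X)$ be the space of maps of class $\xi$. Then evaluation induces an equivalence
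\[
\big(Y\otimes C^*(X)\big)\otimes_{\Sym(H_2(Y)\otimes H^2(X))}\Q\xrightarrow{\ \sim\ }C^*(\Map_\xi(Y,X)),
\]
where the symmetric algebra acts on $\Q$ through $\xi$.
\end{lemma}

\begin{proof}
We argue along the Postnikov tower $X_j$ of $X$. Put $H=H_2(X,\Z)$, so that $X_2=K(H,2)$. Then $Y\otimes C^*(X_2)$ is free on $C_*(Y)\otimes H^2(X)[-2]$. The relative tensor product removes the generators of degree zero. What remains is free on
\[
H^2(X)[-2]\ \oplus\ \big(H_1(Y)\otimes H^2(X)\big)[-1].
\]
Evaluation sends these generators to slant products, which freely generate the cohomology of $\Map_\xi(Y,X_2)\simeq K(H,2)\times K(H^1(Y,H),1)$.

For $j\ge3$, the space $X_j$ is the fiber of a map $X_{j-1}\to E=K(\pi_jX,j+1)$. The space $\Map(Y,E)$ is a product of Eilenberg--MacLane spaces. It is simply connected because $j+1\ge4$, and its cochain algebra is $Y\otimes C^*(E)$. The Eilenberg--Moore theorem gives
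\begin{align*}
C^*(X_j)&=C^*(X_{j-1})\otimes_{C^*(E)}\Q,\\
C^*(\Map_\xi(Y,X_j))&=C^*(\Map_\xi(Y,X_{j-1}))\otimes_{C^*(\Map(Y,E))}\Q .
\end{align*}
Since $Y\otimes-$ preserves pushouts, the assertion passes from $X_{j-1}$ to $X_j$. Finally, $C^*(X)$ is the colimit of the $C^*(X_j)$, and the connectivity of $\Map(Y,X)\to\Map(Y,X_j)$ tends to infinity.
\end{proof}

\begin{proposition}\label{prop:compare}
The realization of $\Gamma(S,\cA_\xi)$ is canonically equivalent to $C^*(Z)$.
\end{proposition}

\begin{proof}
Complexes which are constructible for the chosen triangulation are the same as diagrams of perfect complexes on $P$; see \cite[\S8.1]{KS90}. Their duals generate a full subcategory of $\cD(S)$, equivalent to $\mathrm{Fun}(P^{\op},D(\Q))$. On this subcategory the tensor product is pointwise and $\Gamma(S,-)$ is the limit over $P^{\op}$. By \eqref{eq:bar}, it contains the realizations of $\cA$ and $\cA_\xi$.

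Triangulate $C$ so that each open simplex maps into an open simplex of $S$. Then $\pi^*$ is restriction along a map of posets $\phi:P_C\to P$. By its universal property, the realization of $\cA$ is the left Kan extension, in commutative algebras, of the constant diagram $C^*(X)$. The nerve of $\{\upsilon\in P_C:\phi(\upsilon)\ge\sigma\}$ is a deformation retract of $C_\sigma$. So this Kan extension is the diagram
\[
\sigma\longmapsto C_\sigma\otimes C^*(X).
\]
Evaluation maps it to the diagram $\sigma\mapsto C^*(F(\sigma))$.

The diagram $\cH$ is concentrated in degree zero, and $C^*(F)$ has no cohomology in negative degrees. Hence the space of maps $\cH\to C^*(F)$ is discrete, and a map is determined by its effect on $H^0$. The two maps through $\cA$ and through $\one$ agree, by the definition of $F$. Evaluation therefore extends uniquely to $\cA_\xi\to C^*(F)$. This map is a pointwise equivalence, by \eqref{eq:star} and Lemma~\ref{lem:Haefliger}. Taking the limit over $P^{\op}$ proves the proposition.
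\end{proof}

\subsection{Proof of Theorem~\ref{thm:weight}}
Proposition~\ref{prop:compare} defines the mixed Hodge structure, and Lemma~\ref{lem:weights} gives (1).

Let $(T,\rho,f)$ be an algebraic family. Pull-back by $f$ is an algebra map $A_{C_T}\to\one$ in $\cD_H(C_T)$. By adjunction and base change it gives an algebra map $\rho^*\cA\to\one$ in $\cD_H(T)$. The composite $\rho^*\cH\to\rho^*\cA\to\one$ is dual to the section of $\rho^*R^2\pi_*\Q\otimes H_2(X)$ which records the degrees of $f$. This section is $\rho^*\xi$. The mapping space between two objects of the constructible heart is discrete, and realization is faithful there. We thus obtain a unique extension
\[
\varepsilon_f:\rho^*\cA_\xi\longrightarrow\one .
\]
It induces a map $\Gamma(S,\cA_\xi)\to\Gamma(T,\one)$ in $\cD_H(\pt)$.

We use the notation of Lemma~\ref{lem:cl}. At $\upsilon\in P'$, the realization of $\varepsilon_f$ is induced by the map $C'_\upsilon\otimes C^*(X)\to\Q$ adjoint to $f|_{C'_\upsilon}$. Under Proposition~\ref{prop:compare}, this is evaluation at the point $f\in F'(\upsilon)$. Taking limits shows that the map induced by $\varepsilon_f$ realizes to $\cl^*$. This proves (2).

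We have $K^{\otimes l}=R\pi^l_*\Q$. Let $\iota_l$ be induced by the composite
\[
(K^\vee\otimes A_S)^{\otimes l}\longrightarrow\Sym(K^\vee\otimes A_S)\xrightarrow{\ \iota\ }\cA_\xi .
\]
Its pull-back to $T$, followed by $\varepsilon_f$, is the $l$-th tensor power of the map adjoint to $f^*$. This is the formula in (3). Finally, $\Sym^l$ is a direct summand of the $l$-th tensor power, and $H^a(X^l)$ is pure of weight $a$. So (4) follows from Lemma~\ref{lem:weights}. \qed

\section{Mapping-space classes of projective manifolds}\label{sec:GW}

\subsection{Notation and ordinary classes}\label{sec:ordinary}
We call $W_jH^j$ the \emph{pure} part of the cohomology of a smooth variety or smooth quotient stack. We fix a splitting of the weight filtration which is natural for morphisms of rational mixed Hodge structures and compatible with tensor products. Such a splitting exists over $\Q$; see \cite[\S4]{CH20}.

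Choose very ample line bundles $L_1,\dots,L_r$ on $X$ whose classes form a basis of $\mathrm{NS}(X)_\Q$. Let $\ell_1,\dots,\ell_r$ be the dual basis of the span of the curve classes in $H_2(X)$. For a stable map $f$ in $M$, put
\[
N_i=(\omega_{\log}\otimes f^*L_i^{3})^{\otimes\nu}.
\]
We fix $\nu$ so large that every $N_i$ is very ample with $H^1(N_i)=0$, for every $f$ in $M$.

Let $\fP_{h,m}$ denote the stack of prestable $m$-pointed curves of genus $h$ with $r$ line bundles $N_i$ of fixed total degrees, subject to two conditions. Each $N_i$ has nonnegative degree on each component. A component on which all $N_i$ have degree zero is stable. We suppress the total degrees from the notation. This is a smooth quotient stack of finite type, with universal curve $\fP_{h,m+1}$. We write $q$ for any map which forgets markings.

A dual graph $\Delta$ with multidegrees determines a finite map of smooth stacks
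\[
j_\Delta:\fP_\Delta\longrightarrow\fP_{h,m}.
\]
Here $\fP_\Delta$ is the torus torsor over $\prod_v\fP_{h(v),m(v)}$ which parametrizes the gluings of the line bundles along the edges.

\begin{definition}
A \emph{vertex class} on $\fP_{h,m}$ is a class $q_*(\gamma\cdot\mu)$ with $q:\fP_{h,m+l}\to\fP_{h,m}$ and $l\geq0$. Here $\mu$ is a monomial in the classes $\psi_j$ and $c_1(N_i|_{x_j})$, and $\gamma$ is $1$ or is pulled back from $\Mbar_{h,m+l}$. A \emph{standard class} is a class $j_{\Delta*}\prod_vc_v$, where each $c_v$ is a vertex class.
\end{definition}

By Proposition~\ref{prop:pure} in the appendix, the standard classes span the pure cohomology of $\fP_{h,m}$.

Put $M_l=\Mbar_{g,n+l}(X,\beta)$. Pulling back the $N_i$ from the $n$-pointed stabilization gives a morphism $M_l\to\fP_{g,n+l}$. The map $q:M_l\to M$ is proper and flat, so it has a fiber integration map on cohomology which commutes with base change.

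\begin{definition}
An \emph{ordinary class} on $M$ is a linear combination of classes
\[
q_*(c\cdot\ev^*\alpha),
\]
where $c$ is a standard class on $\fP_{g,n+l}$, $\alpha\in H^*(X^l)$, and $\ev$ is evaluation at the last $l$ markings.
\end{definition}

\begin{lemma}\label{lem:ordinary}
The integral of an ordinary class over $[M]^{\vir}$ is a polynomial in the invariants \eqref{eq:GW}.
\end{lemma}

\begin{proof}
We use the axioms for virtual classes \cite{Beh97}. They are compatible with flat pull-back along forgetful maps. The base change of $j_\Delta$ to $M_l$ is a disjoint union of gluing maps, one for each compatible decomposition $\beta=\sum_v\beta_v$. The refined pull-back of the virtual class is the product of the virtual classes of the vertices, capped with the diagonals of $X$ along the edges.

The pull-back of $\omega_{\log}$ along a stabilization differs from the dualizing sheaf by markings and boundary divisors. Hence $c_1(N_i|_{x_j})$ is a combination of $\ev_j^*c_1(L_i)$, cotangent classes and boundary divisors. Our integral is therefore a sum of products of virtual integrals with four kinds of factors: evaluation classes, cotangent classes, classes from moduli of stable curves, and boundary divisors.

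We remove the boundary divisors one at a time by the splitting axiom. Restriction to a boundary divisor preserves the four kinds of factors and does not increase the number of remaining boundary factors. We use the divisor equation to reach the range $2h-2+m>0$. The comparison of descendants with ancestors \cite{KM98} then removes the cotangent classes. This leaves the numbers \eqref{eq:GW}.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}
Fix a large integer $e$. Let $S$ parametrize the objects $(C,x,N_1,\dots,N_r)$ of $\fP_{g,n}$, of the total degrees determined by $\beta$, together with $e$ sections spanning each $H^0(N_i)$. We require that $C$ lies in $\fU$, that each $N_i$ is very ample with $H^1(N_i)=0$, and that
\[
\xi=\sum_{i=1}^r\frac13\Big(\frac1\nu\,c_1(N_i)-c_1(\omega_{\log})\Big)\otimes\ell_i
\]
is integral on every component. These are open conditions. Thus $S$ is open in a vector bundle over an open substack of $\fP_{g,n}$, and so it is smooth. It is also locally closed in a Hilbert scheme of pointed curves in $(\PP^{e-1})^r$, and so it is quasi-projective. We have obtained a base datum. Let $Z$ be its mapping space.

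\smallskip
\emph{Construction of $\tau$.}
Use the fixed splitting and Theorem~\ref{thm:weight}(1) to write
\[
\kappa(Z)=\kappa_0+\kappa_1,
\]
where $\kappa_0\in W_kH^k(Z)$ and $\kappa_1$ is a sum of components of weight greater than $k$. By Theorem~\ref{thm:weight}(4), $\kappa_0$ is a finite sum of classes $\iota_l(\gamma\otimes\alpha)$ with $\gamma$ of lowest weight.

Let $S_l=S\times_{\fP_{g,n}}\fP_{g,n+l}$. It is smooth, the map $q:S_l\to S$ is proper and flat, and the map $S_l\to C^l$ is proper and surjective. A proper surjection is onto on the lowest weight part of Borel--Moore homology. By \eqref{eq:BM}, $\gamma$ is therefore the push-forward of a pure class $c\in H^*(S_l)$. As a morphism in the derived category, $\gamma$ is the composite of pull-back to $S_l$, cup product with $c$, and the trace of $q$.

The variety $S_l$ is open in a vector bundle over an open substack of $\fP_{g,n+l}$. Pure classes extend from open subsets of smooth quotient stacks. So by Proposition~\ref{prop:pure}, we may take $c$ to be a linear combination of standard classes. Define
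\[
\tau=\sum q_*(c\cdot\ev^*\alpha)\in H^k(M),
\]
where the sum is over the terms of $\kappa_0$.

\smallskip
\emph{Comparison on a projective family.}
Let $b:B\to M$ be a morphism with $B$ smooth and projective, and let $T=B\times_{\fP_{g,n}}S$. For a component $D$ of a stable map we have
\[
\xi(D)=\sum_i(L_i\cdot f_*[D])\,\ell_i=f_*[D].
\]
Hence $T$ is an algebraic family over the base datum. It is the complement, in a vector bundle over $B$, of the locus where the sections fail to span. The codimension of this locus tends to infinity with $e$, independently of $B$. We may thus assume that $H^k(B)\to H^k(T)$ is an isomorphism for every $B$. In particular $H^k(T)$ is pure of weight $k$.

By Theorem~\ref{thm:weight}(2) and naturality of the splitting, $\cl^*\kappa_1=0$. Lemma~\ref{lem:cl} gives $\kappa(T)=\cl^*\kappa_0$. The spaces $T\times_SS_l$ and $T\times_MM_l$ coincide, since both are obtained by adding $l$ markings to the same family of curves. The trace commutes with base change, so Theorem~\ref{thm:weight}(3) gives
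\[
\kappa(T)=\cl^*\kappa_0=\tau|_T .
\]
It follows that $\kappa(B)=b^*\tau$.

Finally, $M$ is a proper Deligne--Mumford stack. By Chow's lemma and resolution of singularities, $[M]^{\vir}$ is a rational combination of classes $b_*[B]$ with $B$ smooth and projective. So $\kappa$ and $\tau$ have the same integral, and Lemma~\ref{lem:ordinary} completes the proof. \qed

\subsection{Minimal rational curves}
We now prove Theorem~\ref{thm:minimal}. Here one parameter space serves for both targets. Let $S$ parametrize a smooth rational curve together with $e$ vector fields spanning its Lie algebra of vector fields. This is the free quotient of a complex Stiefel variety by $PGL_2$. Put
\[
\xi=-\tfrac12c_1(\omega)\otimes\beta,\qquad \xi'=-\tfrac12c_1(\omega)\otimes\beta',
\]
and let $Z$ and $Z'$ be the two mapping spaces.

The fibers of $\pi$ are smooth, so $Z$ is the homotopy pull-back of $\fB\to BPGL_2$ along $S\to BPGL_2$. The connectivity of the latter map tends to infinity with $e$. We may therefore view the mapping-space classes as elements $z\in H_*(Z)$ and $z'\in H_*(Z')$. As in the previous proof, $z$ and $z'$ vanish on all components of $H^k$ of weight greater than $k$.

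\begin{lemma}\label{lem:formal}
There is a homotopy equivalence $X_\Q\to X'_\Q$ inducing $\varphi$ such that the induced isomorphism $H^*(Z')\to H^*(Z)$ preserves the weight splittings and sends $\iota_l(\gamma\otimes\alpha)$ to $\iota_l(\gamma\otimes\varphi^{\otimes l}\alpha)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the derived category of graded rational vector spaces. The fixed splitting factors the realization functor of $\cD_H(\pt)$ through a symmetric monoidal functor to $\mathcal G$. Put
\[
\cD^{\rm gr}(T)=\cD_H(T)\otimes_{\cD_H(\pt)}\mathcal G .
\]
The adjunctions defining $\pi_\sharp$ and $\Gamma$ are linear over $\cD_H(\pt)$ and preserve colimits. They therefore pass to $\cD^{\rm gr}$, and realization factors through $\cD^{\rm gr}$. Consequently $\Gamma(S,\cA_\xi)$, with its weight grading and the map $\iota$, is a functor of $\beta$ and of the image $A^{\rm gr}$ of $A$ in commutative algebras in $\mathcal G$. The map $H^2(X)[-2]\to A^{\rm gr}$ is not an additional datum, since it is the inclusion of the weight two part.

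The cohomology $H^j(A^{\rm gr})$ is concentrated in weight $j$. Truncating the weight $j$ part in degree $j$, for every $j$, gives an equivalence of algebras $A^{\rm gr}\simeq H^*(X)$; compare \cite{CH20}. The same holds for $X'$. Hence $\varphi$ gives an equivalence of weight-graded algebras $A'^{\rm gr}\simeq A^{\rm gr}$.

After forgetting the weights, Sullivan's theory realizes it by a homotopy equivalence $X_\Q\to X'_\Q$. Rationalizing the target does not change the rational cohomology of $Z$, and the evaluation map in Proposition~\ref{prop:compare} is natural in the target. So the induced map on cohomology is the graded one constructed above.
\end{proof}

By Theorem~\ref{thm:weight}(4), it remains to compare $z$ and $z'$ on the classes $\iota_l(\gamma\otimes\alpha)$ with $\gamma$ pure. The variety $C^l$ is now smooth, and it is open in a vector bundle over $[(\PP^1)^l/PGL_2]$. Its pure cohomology is generated by the cotangent classes of the factors and by $\pi_*(c_1(\omega)^3)$. By Theorem~\ref{thm:weight}(3), the numbers to be compared are linear combinations of
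\[
\int_{[M]^{\vir}}\prod_{j=1}^l\pi_*\big(c_1(\omega)^{a_j}f^*\alpha_j\big).
\]
These are descendant invariants with markings of infinitesimal weight. By the wall-crossing formula of Alexeev and Guy \cite{AG08}, each equals
\[
\sum_{\Pi}(-1)^{l-|\Pi|}\Big\langle\prod_{J\in\Pi}\tau_{a_J-|J|+1}(\alpha_J)\Big\rangle_{0,\beta}.
\]
Here $\Pi$ runs over the set partitions of $\{1,\dots,l\}$, $a_J=\sum_{j\in J}a_j$ and $\alpha_J=\prod_{j\in J}\alpha_j$. Koszul signs are understood, and descendants of negative order are zero. By hypothesis, $\varphi$ identifies these sums for $X$ and $X'$. Hence the equivalence of Lemma~\ref{lem:formal} sends $z$ to $z'$. This proves Theorem~\ref{thm:minimal}. \qed

\appendix
\section{Pure cohomology of the Picard stacks}\label{app}

Weights on smooth quotient stacks are defined by approximation with smooth varieties. We use three standard facts. Restriction to an open substack is surjective on pure cohomology. So is pull-back to a torus torsor, which is open in a vector bundle. For a smooth closed substack $Y\subset U$ of codimension $c$, the Gysin sequence gives an exact sequence
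\begin{equation}\label{eq:gysin}
W_{j-2c}H^{j-2c}(Y)(-c)\longrightarrow W_jH^j(U)\longrightarrow W_jH^j(U\setminus Y)\longrightarrow0 .
\end{equation}

Let $\fP^\circ_{h,m}\subset\fP_{h,m}$ be the locus of smooth curves. When $m=0$ we assume that some total degree is positive, which is the case in our application.

\begin{lemma}\label{lem:vertex}
The restrictions of the vertex classes span the pure cohomology of $\fP^\circ_{h,m}$.
\end{lemma}

\begin{proof}
Suppose first that $m\ge1$. Trivializing the $N_i$ at $x_1$ gives
\[
\fP^\circ_{h,m}=J\times B\mathbb G_m^r,
\]
where $p:J\to\mathcal M$ is a fiber product of $r$ relative Picard varieties over the stack $\mathcal M$ of smooth pointed curves. The cohomology of the second factor is generated by the classes $c_1(N_i|_{x_1})$.

If $h=0$, then $J=\mathcal M$. Its pure cohomology is $\Q[\psi_1]$ for $m\le2$ and $\Q$ for $m\ge3$. The lemma follows in this case.

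Let $h\ge1$, so that $\mathcal M$ is a Deligne--Mumford stack. Let $\pi:\mathcal C\to\mathcal M$ be the universal curve. Let $\theta_i$ be the Chern class of the universal line bundle $N_i$ on $\mathcal C\times_{\mathcal M}J$, trivialized at $x_1$. For indices $i_1,\dots,i_l$, the correspondence $\prod_j\mathrm{pr}_j^*\theta_{i_j}$ on $\mathcal C^l\times_{\mathcal M}J$ defines a morphism
\[
R\pi^l_*\Q\longrightarrow Rp_*\Q .
\]
The cohomology of a fiber of $p$ is generated by the slant products of the $\theta_i$ with the first homology of the curve. Hence a finite direct sum of these morphisms is surjective on every cohomology sheaf.

By Deligne's degeneration and semisimplicity theorems, source and target are direct sums of shifted semisimple local systems. The morphism therefore has a section in the derived category, and it is surjective on hypercohomology. It is given by algebraic correspondences, so by strictness it is surjective on pure parts. Thus the pure cohomology of $J$ is spanned by the fiber integrals of
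\[
\gamma\cdot\prod_j\mathrm{pr}_j^*\theta_{i_j},\qquad \gamma\in H^*(\mathcal C^l)\text{ pure}.
\]
The preimage of $\mathcal M$ in $\Mbar_{h,m+l}$ maps properly and birationally to $\mathcal C^l$. Pull $\gamma$ back to it and extend to $\Mbar_{h,m+l}$. This writes each fiber integral, multiplied by any monomial in the $c_1(N_i|_{x_1})$, as a combination of vertex classes.

Suppose now that $m=0$, and let $N_i$ have degree $d_i>0$. The map $q:\fP^\circ_{h,1}\to\fP^\circ_{h,0}$ is the universal curve. Any pure class $y$ equals
\[
d_i^{-1}q_*\big(q^*y\cdot c_1(N_i|_{x_1})\big).
\]
This reduces the lemma to the case $m=1$.
\end{proof}

\begin{proposition}\label{prop:pure}
The standard classes span the pure cohomology of $\fP_{h,m}$.
\end{proposition}

\begin{proof}
Stratify $\fP_{h,m}$ by dual graphs with multidegrees. There are finitely many strata, and they are smooth. Over the stratum of $\Delta$, the map $j_\Delta$ restricts to a finite \'etale cover by a torus torsor over $\prod_v\fP^\circ_{h(v),m(v)}$. By Lemma~\ref{lem:vertex} and the K\"unneth formula, the pure cohomology of this cover is spanned by products of vertex classes. Their push-forwards span the pure cohomology of the stratum.

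Add the strata one at a time, in order of increasing codimension, and apply \eqref{eq:gysin}. At each step, the kernel of restriction on pure cohomology is spanned by restrictions of the classes $j_{\Delta*}\prod_vc_v$. The proposition follows by induction.
\end{proof}

\end{document}
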